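\documentclass[11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{The isometric embedding problem for \\ Alexandrov-Nirenberg surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alexandrov-Nirenberg surfaces arise as the positively curved parts of tight surfaces in $\R^3$, and their embedding equation degenerates along the boundary. We show that every metric close to that of such a surface embeds smoothly after a correction by finitely many parameters, and we find the obstruction to removing the correction. We then answer the existence problem for these surfaces in the negative: among the metrics satisfying the known necessary conditions, the realizable ones are nowhere dense.
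\end{abstract}
\maketitle

\section{Introduction}

Chau and Weinkove \cite{CW1, CW2} constructed solutions of several degenerate parabolic equations which are smooth up to a free boundary. They pass to a scalar equation on a fixed domain, verify the condition of Fichera \cite{Fi} for its linearization, and combine estimates of Kohn-Nirenberg type \cite{KN} with the Nash-Moser theorem. The central point is that Fichera's condition takes the place of a boundary condition.

Here we bring this idea to a problem in classical surface theory. In this problem the absence of a boundary condition has two consequences. It gives an existence theorem. It also leaves no freedom to impose the boundary behavior which the geometry demands, and this gives an obstruction.

A closed surface in $\R^3$ has $\int K^+ \ge 4\pi$, and is called \emph{tight} if equality holds. Alexandrov \cite{A} proved that analytic tight surfaces are rigid. Nirenberg \cite{N2} studied smooth tight surfaces with $dK \neq 0$ on $\{K=0\}$. He showed that the part $\{K \ge 0\}$ is rigid, and that it is bounded by convex plane curves along which the normal is constant. The outer half of a torus of revolution is the basic example.

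To describe these surfaces intrinsically, let $\Sigma$ be a sphere with $J \ge 1$ open discs removed, and let $\Gamma_1, \ldots, \Gamma_J$ be its boundary circles. For a metric $g$ on $\Sigma$, let $s$ be arclength on $\Gamma_j$ from a fixed base point. Let $k$ be the geodesic curvature, with the sign which is positive for the exterior of a round disc in the plane. Put $\theta(s) = \int_0^s k$ and
$$\cH(g) = \bigg( \int_{\Gamma_j} k\, ds - 2\pi, \ \int_{\Gamma_j} e^{i\theta}\, ds \bigg)_{j=1,\ldots,J} \in \R^{3J}.$$
We call a smooth metric $g$ \emph{admissible} if
\begin{equation} \label{adm}
K>0 \ \textrm{ in } \Sigma \setminus \partial\Sigma, \qquad K=0, \ dK \neq 0, \ k>0 \ \textrm{ on } \partial \Sigma, \qquad \cH(g)=0.
\end{equation}
The conditions on $k$ and $\cH$ say that each $\Gamma_j$ has the curvature of a closed convex plane curve. By Gauss-Bonnet they give $\int_{\Sigma} K = 4\pi$.

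An \emph{Alexandrov-Nirenberg surface} is an immersion $r: \Sigma \rightarrow \R^3$ whose metric $dr \cdot dr$ is admissible and whose unit normal is constant on each $\Gamma_j$. It is smooth unless we say otherwise. Examples exist for every $J$: flatten a round sphere, in a rotationally symmetric way, near $J$ points. The conditions (\ref{adm}) are the known necessary ones, and the analogue of the Weyl problem is the following.

\begin{question}
Is every admissible metric induced by an Alexandrov-Nirenberg surface?
\end{question}

Han-Hong-Huang \cite{HHH} proposed to attack the existence problem for these surfaces by the continuity method, following Nirenberg's solution \cite{N1} of the Weyl problem. They proved the compactness theorem needed for closedness. (They take the constancy of the normal from \cite{N2}, while we include it in the definition.) To our knowledge both openness and the existence question have remained unsettled.

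Our first result is the form of openness which does hold. Fix an Alexandrov-Nirenberg surface $r_0$, with metric $g_0$, and extend it smoothly a little beyond its boundary. Write $\Sigma_{\delta}$ for $\Sigma$ together with an exterior collar of width $\delta$. The curvature is negative in this collar.

\begin{theorem} \label{thmopen}
For small $\delta>0$ there are smooth symmetric tensors $h_1, \ldots, h_{3J}$ on $\Sigma_{\delta}$ with the following property. For every metric $g$ on $\Sigma_{\delta}$ in a $C^{\infty}$ neighborhood of $g_0$, there are $a \in \R^{3J}$ and a smooth embedding $r: \Sigma_{\delta} \rightarrow \R^3$ with
$$dr \cdot dr = g + h_a, \qquad h_a := \sum_i a_i h_i.$$
Up to rigid motions, $(r,a)$ is the only solution near $(r_0,0)$, and it is a smooth tame function of $g$.
\end{theorem}

For metrics whose curvature changes sign cleanly, embeddings were previously constructed near a point by Lin \cite{Lin} and near a closed curve by Dong \cite{Dong}; see also \cite{Cao, HH}. Theorem \ref{thmopen} includes the whole positively curved region. It leads to a necessary and sufficient condition for the local form of the Question.

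\begin{theorem} \label{thmcrit}
There are $C^{\infty}$ neighborhoods $\mathcal{U}$ of $r_0|_{\Sigma}$ and $\mathcal{V}$ of $g_0|_{\Sigma}$, and a smooth tame map $\cO: \mathcal{V} \rightarrow C^{\infty}(\partial \Sigma, \R^3)$, such that for admissible $g \in \mathcal{V}$ the following are equivalent:
\begin{enumerate}
\item[(i)] $g$ is induced by an immersion in $\mathcal{U}$;
\item[(ii)] $g$ is induced by an Alexandrov-Nirenberg surface in $\mathcal{U}$;
\item[(iii)] $\cO(g)=0$.
\end{enumerate}
The derivative of $\cO$ at $g_0$ has infinite rank, even on tensors supported in the interior of $\Sigma$.
\end{theorem}

The obstruction persists when the surface is not assumed to be smooth, or close to $r_0$.

\begin{theorem} \label{thmno}
There is a smooth symmetric tensor $h$, supported in the interior of $\Sigma$, such that for all small $\ve>0$ no admissible metric $g$ with
$$\| g - g_0 - \ve h \|_{C^3(\Sigma)} < \ve^2$$
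is induced by an Alexandrov-Nirenberg surface of class $C^2$. Consequently, for every $J$, the metrics of smooth Alexandrov-Nirenberg surfaces are nowhere dense among admissible metrics in the $C^{\infty}$ topology.
\end{theorem}

So the answer to the Question is no. The metrics $g_0 + \ve h$ are admissible and equal $g_0$ near $\partial \Sigma$, so the answer cannot be repaired by adding further local conditions at the boundary.

\begin{corollary} \label{corclosed}
Let $g$ be as in Theorem \ref{thmno}. A closed Riemannian surface which contains $(\Sigma, g)$ and has $K \le 0$ outside $\Sigma$ admits no $C^3$ isometric immersion in $\R^3$, although it satisfies $\int K^+ = 4\pi$.
\end{corollary}

We make no claim about immersions of $\Sigma$ alone which are far from $r_0$ and whose normal varies along the boundary. These are not Alexandrov-Nirenberg surfaces in the above sense.

There is one important difference from \cite{CW2}. There the boundary remains characteristic for all nearby functions, and here it does not. We therefore cross the parabolic curve, and use Fichera's condition as a positivity condition which survives perturbation. The multiplier argument is of the kind used for mixed type equations by Friedrichs \cite{Fr}, Lin \cite{Lin} and Kuz'min \cite{Ku}. Extending across a degenerate boundary to obtain a stable Fredholm problem is also the strategy of Vasy \cite{Va}. Our integral identities are versions of those of Blaschke and Herglotz \cite{He}; for their use on these surfaces, with Wirtinger's inequality at the boundary, see \cite{HH, LX}.

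Section \ref{seclinear} contains the linear theory. In Section \ref{secchange} we reduce the linearized embedding equation to a scalar equation and study it at the boundary. Theorems \ref{thmopen} and \ref{thmcrit} are proved in Section \ref{secopen}, and Theorem \ref{thmno} and Corollary \ref{corclosed} in Section \ref{secno}.

\section{Existence without boundary conditions for equations of mixed type} \label{seclinear}

Use coordinates $(s,t)$ near each $\Gamma_j$, with $s$ periodic and $t>0$ inside $\Sigma$. Sets such as $\{ t \ge \delta\}$ are understood to include the rest of $\Sigma$, so that $\Sigma_{\delta} = \{ t \ge -\delta \}$. We consider second order operators with smooth real coefficients which near $\partial \Sigma$ have the form
\begin{equation} \label{form}
Pu = u_{ss} + 2\beta u_{st} + \alpha u_{tt} + b u_t + \gamma u_s + cu.
\end{equation}
Let $P_0$ be one such operator, defined on a neighborhood of $\Sigma$. Assume that
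\begin{equation} \tag{E}
\textrm{the principal part of $P_0$ is positive definite on } \{t>0\},
\end{equation}
that it degenerates at the boundary,
\begin{equation} \tag{A}
\alpha = \beta = 0, \quad \alpha_t>0, \quad \textrm{on } \{t=0\},
\end{equation}
and that Fichera's condition holds:
\begin{equation} \tag{B}
b - \alpha_t - \beta_s \ge 0, \quad \textrm{on } \{t=0\}.
\end{equation}
These are the conditions of \cite[Section 2]{CW2}, in the version which allows equality in (B). Write $\| \cdot \|_m$ for the norm of $H^m = H^m(\Sigma_{\delta})$, and $[P]_m$ for the $C^m$ norm of the coefficients.

\begin{theorem} \label{thmlinear}
For every small $\delta>0$ there is a $C^2$ neighborhood $\mathcal{N}$ of $P_0$, among operators on $\Sigma_{\delta}$ of the form (\ref{form}), such that:
\begin{enumerate}
\item[(i)] For $P \in \mathcal{N}$, $m \ge 0$ and $u \in H^{m+2}$,
$$\| u \|_{m+1} \le C_m \left( \| Pu \|_m + (1+[P]_{m+2}) \| u \|_0 \right).$$
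\item[(ii)] For $P \in \mathcal{N}$ and $m \ge 1$ there is an injective bounded operator $G: H^m \rightarrow H^{m+1}$ such that $PG - I$ is a compact operator on $H^m$.
\item[(iii)] If $u \in C^2(\Sigma_{\delta})$ solves $P_0 u=0$ and vanishes on $\Sigma$, then $u=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\mu = (m+1)\mu_0$, consider the quadratic forms
$$q_m(X,Y) = \mu X^2 + (\gamma + 2m \beta_t + 2\mu \beta) XY + \left( b - \alpha_t - \beta_s + (m+\tfrac12) \alpha_t + \mu \alpha \right) Y^2.$$
Note that $q_m = q_0 + m(q_1-q_0)$. For $P_0$ at $t=0$, conditions (A) and (B) show that the coefficients of $Y^2$ in $q_0$ and $q_1-q_0$ are positive, and that only the coefficients of $X^2$ depend on $\mu_0$. Fix $\mu_0$ so large that both forms are positive definite there. We can then choose $\delta$, and after it $\mathcal{N}$, so that for $P \in \mathcal{N}$:
\begin{itemize}
\item all the forms $q_m$ are uniformly positive definite for $|t| \le 2\delta$;
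\item $\alpha<0$ on $\{t=-\delta\}$;
\item $P$ is uniformly elliptic on $\{ t \ge \delta/8\}$.
\end{itemize}
We also take $\delta$ so small that $P_0$ has $\alpha \le 0$ for $-\delta \le t \le 0$.

(i) We may assume $u$ is smooth. Put $E_m = \| u \|_m + [P]_{m+2} \| u \|_0$. By interpolation,
$$[P]_j \| u \|_l \le C E_m, \quad \textrm{whenever } l \le m, \ j+l \le m+2.$$
Suppose first that $u$ is supported in $\{t<2\delta\}$, and let $v = \partial_t^m u$. Since the coefficient of $u_{ss}$ is constant,
$$\partial_t^m Pu = v_{ss} + 2\beta v_{st} + \alpha v_{tt} + (b+m\alpha_t) v_t + (\gamma + 2m\beta_t) v_s + R, \qquad \| R \|_0 \le CE_m.$$
Multiplying by $v_t - \mu v$ and integrating by parts with respect to $ds\,dt$,
\begin{equation} \label{energy}
\begin{split}
\int (\partial_t^m Pu - R)(v_t - \mu v) = {} & \int q_m(v_s, v_t) + O(\| v \|_0 \| v \|_1) \\
& + \frac12 \int_{t=-\delta} \left( v_s^2 - \alpha (v_t - \mu v)^2 + \alpha \mu^2 v^2 \right) ds.
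\end{split}
\end{equation}
The first two boundary terms are nonnegative, and $\int_{t=-\delta} v^2 \le C \| v \|_0 \| v \|_1$. Hence $\| v \|_1 \le C (\| Pu \|_m + E_m)$.

This controls the derivatives of $u$ of order $m+1$ which contain at most one $\partial_s$. The others follow by induction on the number of $\partial_s$'s, by solving (\ref{form}) for $u_{ss}$ and differentiating. Thus
\begin{equation} \label{almost}
\| u \|_{m+1} \le C ( \| Pu \|_m + E_m).
\end{equation}

For general $u$, interior elliptic estimates for the differentiated equation bound $\| u \|_{H^{m+1}(\{t \ge \delta\})}$ by the right side of (\ref{almost}). Apply (\ref{almost}) to $\chi u$, where the cutoff $\chi$ equals $1$ for $t \le \delta$ and is supported in $\{t<2\delta\}$. The commutator $[P,\chi]$ has first order and is supported in $\{t \ge \delta\}$, so (\ref{almost}) holds for $u$. Absorbing $\| u \|_m$ by interpolation gives (i).

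(ii) Here constants may depend on $P$ and $m$. It suffices to find $\Lambda>0$ and a bounded right inverse $G: H^m \rightarrow H^{m+1}$ of $P - \Lambda$.

Regard each collar $\{-\delta \le t \le 2\delta\}$ as part of a flat torus, and extend the coefficients in (\ref{form}) smoothly. Adding to $b$ a large nonnegative function which vanishes on the collar, we make $q_0$ and $q_m$ positive definite on the whole torus. Let $\Pi$ be the orthogonal projection onto trigonometric polynomials of degree at most $l$. We seek $u = \Pi u$ with $\Pi (P - \Lambda) u = \Pi f$.

Since $\Pi$ commutes with derivatives, we can use (\ref{energy}), now without boundary terms. At order zero the term $-\Lambda u$ contributes $\mu_0 \Lambda \| u \|_0^2$. So for large $\Lambda$,
\begin{equation} \label{Lambda}
\| u \|_1 + \Lambda^{1/2} \| u \|_0 \le C \| f \|_0,
\end{equation}
with $C$ independent of $l$ and $\Lambda$. In particular the finite dimensional problem is uniquely solvable. At order $m$, the proof of (\ref{almost}) together with (\ref{Lambda}) gives $\| u \|_{m+1} \le C_{\Lambda} \| f \|_m$. Letting $l \rightarrow \infty$ we get a solution of $(P-\Lambda)u=f$, unique by (\ref{Lambda}). Denote it by $G_1 f$.

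Let $G_2$ be the solution operator of the Dirichlet problem for $P-\Lambda$ on $\{t \ge \delta/8\}$. It also satisfies (\ref{Lambda}) and maps $H^m$ to $H^{m+1}$.

Choose $\chi_1 + \chi_2=1$ with $\chi_1=1$ for $t \le \delta/2$ and $\chi_1=0$ for $t \ge \delta$. Choose cutoffs $\tilde\chi_1$, $\tilde\chi_2$, supported in $\{t<2\delta\}$ and $\{t>\delta/8\}$ respectively, with $\tilde\chi_i=1$ near the support of $\chi_i$. Put
$$u_i = G_i(\chi_i f), \qquad G_0 f = \tilde\chi_1 u_1 + \tilde\chi_2 u_2,$$
where $\chi_1 f$ is extended to the tori by an operator bounded on both $L^2$ and $H^m$. Then $(P-\Lambda)G_0 = I + S$, with $Sf = \sum_i [P, \tilde\chi_i] u_i$.

Near the support of $d\tilde\chi_i$, the function $u_i$ solves the homogeneous elliptic equation $(P-\Lambda)u_i=0$. Hence $S$ is bounded from $L^2$ to $H^m$. Moreover Caccioppoli's inequality and (\ref{Lambda}) give
$$\| Sf \|_0 \le C \sum_i \| u_i \|_0 \le C \Lambda^{-1/2} \| f \|_0.$$
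For large $\Lambda$, $I+S$ is therefore invertible on $L^2$, and so also on $H^m$. Take $G = G_0 (I+S)^{-1}$.

(iii) Multiply the equation by $e^{\lambda t} u_t$ and integrate over $-\delta \le t \le 0$. The boundary term is $\frac12 \int_{t=-\delta} e^{\lambda t} (u_s^2 - \alpha u_t^2) \ge 0$, so
$$\int e^{\lambda t} \left( \tfrac{\lambda}{2} u_s^2 + \left( b - \tfrac12 \alpha_t - \beta_s - \tfrac{\lambda}{2} \alpha \right) u_t^2 + \gamma u_s u_t + c u u_t \right) \le 0.$$
Since $q_0>0$ and $\alpha \le 0$, the coefficient of $u_t^2$ has a positive lower bound independent of $\lambda>0$. Since $u=0$ at $t=0$, we have $\int e^{\lambda t} u^2 \le 4\lambda^{-2} \int e^{\lambda t} u_t^2$. Taking $\lambda$ large gives $u=0$.
\end{proof}

We will use the Nash-Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. Let $\Phi$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $D\Phi$ is invertible at every point, and that the family of inverses is continuous and satisfies tame estimates. Then $\Phi$ is locally invertible, and its local inverses are smooth and tame. Spaces of smooth sections over a compact manifold with boundary are tame, as are their closed subspaces of finite codimension.

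\section{Reduction to a scalar equation and linearization} \label{secchange}

\subsection{The geometry of the boundary}

For an immersion $r$ with metric $g$ and unit normal $n$, write $A = dn \cdot dr$ for the second fundamental form. We choose $n$ so that $A>0$ in the positively curved part of $\Sigma$, and orient $\Sigma$ by $n$. Tangent vectors are identified with their images in $\R^3$, and symmetric tensors with endomorphisms. With $\rho = |r|^2/2$ and $p = r \cdot n$,
\begin{equation} \label{darboux}
r = \nabla \rho + pn, \qquad \nabla^2 \rho = g - pA, \qquad \nabla p = A \nabla \rho.
\end{equation}
For a symmetric tensor $W$ put $W^* = (\operatorname{tr} W) g - W$. Then $W^* \cdot W = 2 \det W$ and $W^* \cdot A = A^* \cdot W$. The Codazzi equation for $W$ is equivalent to $\Div W^*=0$.

The next lemma is classical (cf. \cite{N2}), and we include the short proof.

\begin{lemma} \label{lemtight} \
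\begin{enumerate}
\item[(i)] A $C^2$ Alexandrov-Nirenberg surface, together with the plane discs spanning its boundary curves, is the boundary of a convex body.
\item[(ii)] Let $M$ be a compact surface containing $\Sigma$ in its interior. Let $r: M \rightarrow \R^3$ be a $C^3$ immersion whose metric is admissible on $\Sigma$ and has $K \le 0$ elsewhere. If every linear function attains its maximum over $r(M)$ at an interior point of $M$, then $n$ is constant on each $\Gamma_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), each boundary curve lies in a tangent plane and is convex, with the surface on its outer side. Let $M$ be the $C^1$ immersed sphere obtained by adding the discs.

In both cases, for almost every unit vector $e$ the maximum of $e \cdot r$ is attained at an interior point of $\Sigma$, where $n=e$. In (ii) this uses Sard's theorem. Since $\int_{\Sigma} K = 4\pi$, the area formula shows that almost every $e$ is the normal at exactly one interior point of $\Sigma$. So the tangent plane at almost every point of $\Sigma$ supports $r(M)$, and by continuity this holds at every point of $\Sigma$. In (i), the immersed sphere is then a covering of the boundary of its convex hull, and the claim follows.

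For (ii), take a point of $\partial \Sigma$. There $A$ has rank one, since $dK \neq 0$. Write the surface as a graph $u(x,y) = \kappa y^2/2 + O(|(x,y)|^3)$ over its tangent plane. Since $u \ge 0$ we have $u_{xxx}(0)=0$, and so $K_x(0)=0$. Hence the kernel of $A$ is tangent to $\partial \Sigma$, and $n$ is constant along it.
\end{proof}

Let $r$ be an Alexandrov-Nirenberg surface. By Lemma \ref{lemtight}(i) we may place the origin so that $p>0$. Take geodesic coordinates near $\Gamma_j$, in which
$$g = dt^2 + B^2 ds^2, \qquad B = 1 + kt + O(t^2).$$
On $\Gamma_j$ the function $p$ is constant, $A_{ss}=A_{st}=0$, and for any function $\phi$,
\begin{equation} \label{hess}
\nabla_{ss} \phi = \phi_{ss} + k \phi_t, \qquad \nabla_{st} \phi = \phi_{st} - k \phi_s.
\end{equation}
Write $N = A_{tt}$ on $\Gamma_j$. The Codazzi equation $\nabla_t A_{ss} = \nabla_s A_{st}$ and the Gauss equation give
\begin{equation} \label{codazzi}
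\partial_t A_{ss} = kN, \qquad K_t = kN^2, \qquad \textrm{on } \Gamma_j.
\end{equation}
In particular $N>0$.

\subsection{The scalar equation}

The linearization of $r \mapsto dr \cdot dr$ is
$$L_r \tau = dr \cdot d\tau + d\tau \cdot dr.$$
We reduce $L_r\tau=h$ to an equation for $\phi = r \cdot \tau$, the variation of $\rho$. This is the linearized Darboux equation, and its derivation involves no division by $K$. For any immersion with $p>0$, define
$$P\phi = \Div (p^{-2} A^* \nabla \phi) + 2Kp^{-3} \phi, \qquad q = \frac{\phi - \nabla \rho \cdot \nabla \phi}{p}, \qquad W = -\frac{\nabla^2 \phi + qA}{p}.$$
Since $\Div A^*=0$ and $A^* \nabla p = K \nabla \rho$,
\begin{equation} \label{AW}
A^* \cdot W = -p\, P\phi.
\end{equation}

\begin{lemma} \label{lemreduce}
There are linear differential operators $v(\phi,h)$, $\eta(\phi,h)$ and $Qh$, of orders at most $1$, $2$ and $2$, whose coefficients are smooth functions of the $3$-jet of $r$, with the following properties. Here $v$ is an $\R^3$-valued function, $\eta$ is an $\R^3$-valued one-form, and $dS$ is the area form.
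\begin{enumerate}
\item[(i)] $d\eta = (Qh - P\phi)\, r\, dS$. If $h=0$ then $\eta = n \times W$ and $dv = r \times \eta$.
\item[(ii)] We have $L_r \tau = h$ and $r \cdot \tau = \phi$ if and only if $\tau = v + y \times r$ for some $y$ with $dy = \eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the vector valued one-form $X \mapsto \frac12 hX$. Then $L_r \tau = h$ holds exactly when $d\tau = \sigma + y \times dr$ for some $\R^3$-valued function $y$. Since $r$ is transverse to the surface, we can define $v$ by
$$v \cdot r = \phi, \qquad v \cdot dr = d\phi - r \cdot \sigma.$$
Then $r \cdot (dv - \sigma)=0$, so $dv = \sigma + r \times \eta$. This determines $\eta$ up to adding $\vartheta r$, for a scalar one-form $\vartheta$.

Write $(\xi \wedge \eta)(X,Y) = \xi(X) \times \eta(Y) - \xi(Y) \times \eta(X)$, which is symmetric in $\xi$ and $\eta$. From $ddv=0$,
$$d\sigma + dr \wedge \eta + r \times d\eta = 0,$$
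so $d\sigma + dr \wedge \eta$ takes values in $r^{\perp}$. The map $\vartheta \mapsto dr \wedge (\vartheta r)$ is an isomorphism onto two-forms with values in $r^{\perp}$. Hence there is exactly one $\eta$ with
\begin{equation} \label{eta}
dv = \sigma + r \times \eta, \qquad d\sigma + dr \wedge \eta=0,
\end{equation}
and for it $d\eta$ is parallel to $r$. For any $y$ we have
\begin{equation} \label{dtau}
d(v + y \times r) = \sigma + y \times dr + (dy - \eta) \times r,
\end{equation}
which gives one direction of (ii). Conversely, if $d\tau = \sigma + y \times dr$, then $\tau - y \times r$ satisfies the equations defining $v$, and $dy$ satisfies (\ref{eta}).

By linearity it remains to prove (i) when $h=0$. Then $v = \nabla \phi + qn$, and the tangential part of $dv$ is $-pW$. Since $r \cdot dv=0$, this gives $dv = r \times (n \times W)$. The symmetry of $W$ gives $dr \wedge (n \times W)=0$, so $\eta = n \times W$. Differentiating $n \cdot \eta=0$, in a positive orthonormal frame,
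$$n \cdot d\eta (e_1,e_2) = -Ae_1 \cdot (n \times We_2) + Ae_2 \cdot (n \times We_1) = A^* \cdot W.$$
Now use (\ref{AW}).
\end{proof}

Linearizing (\ref{darboux}) and $p^2 = 2\rho - |\nabla \rho|^2$ shows that, on an open set where $L_r\tau=0$, the variations of $p$ and $A$ in the direction $\tau$ are $q$ and $W$.

\subsection{The linearization at an Alexandrov-Nirenberg surface}

On $\Gamma_j$ we also use the parameter $\theta \in \R/2\pi\mathbb{Z}$, with $d\theta = k\,ds$.

\begin{theorem} \label{thmtechnical}
Let $r$ be an Alexandrov-Nirenberg surface with metric $g$.
\begin{enumerate}
\item[(i)] After division by a positive function, $P$ has the form (\ref{form}) and satisfies (E), (A) and (B).
\item[(ii)] The derivative $D\cH$ at $g$ is onto $\R^{3J}$, and $D\cH(L_r \tau)=0$ for all $\tau \in C^2(\Sigma,\R^3)$.
\item[(iii)] Suppose $\phi \in C^3(\Sigma)$ satisfies $P\phi=0$ at the points of $\Gamma_j$, and put $f = \phi_s$. Then on $\Gamma_j$,
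$$W_{ss}=0, \qquad W_{st} = \frac{k}{p} (f_{\theta\theta} + f), \qquad \int_{\Gamma_j} W_{st}\, r_s\, ds=0.$$
Moreover $I_j(\phi) := \int_{\Gamma_j} W_{st} \phi_s\, ds \le 0$, with equality only if $W_{st} \equiv 0$ on $\Gamma_j$.
\item[(iv)] If $\phi \in C^3(\Sigma)$ solves $P\phi=0$, then $W=0$ and $\phi = c \cdot r$ for a constant vector $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Condition (E) holds because $A>0$ in the interior. The coefficient of $\partial_s^2$ is $N/p^2>0$ on $\Gamma_j$. After dividing by it, (\ref{codazzi}) gives $\alpha = kt + O(t^2)$ and $\beta = O(t)$. Since $P$ is in divergence form, $b = \alpha_t = k$ on $\Gamma_j$. Thus (B) holds with equality.

(ii) Adding $2t\psi(s)\, ds^2$ to $g$ near $\Gamma_j$ changes $k$ to $k+\psi$ and leaves arclength unchanged. The resulting variation of the $j$th part of $\cH$ is $( \int \psi\, ds, \ -i \int \psi \xi\, ds )$, where $\xi(s) = \int_0^s e^{i\theta}$. The functions $1$, $\operatorname{Re} \xi$, $\operatorname{Im} \xi$ are linearly independent, so $D\cH$ is onto.

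Next let $\pi$ be the orthogonal projection along the constant normal $n_j$ of $\Gamma_j$. Put $z = n_j \cdot r$ and $w = n_j \cdot \tau$. Near $\Gamma_j$ the metric of $r + \ve\tau$ is the flat metric of $\pi(r+\ve\tau)$, plus $dz^2 + 2\ve\, dz\, dw + O(\ve^2)$. Since $z_t = O(t)$ and $z_s = O(t^2)$, the tensor $dz^2 + 2\ve\, dz\, dw$ affects neither the arclength nor the geodesic curvature of $\Gamma_j$. For the flat metric, $\Gamma_j$ is a closed plane curve of turning number one. Hence $\cH = O(\ve^2)$ for the metric of $r+\ve\tau$.

(iii) By (\ref{AW}) we have $NW_{ss}=0$. By (\ref{hess}) this says $\phi_t = -f_{\theta}$, and the formula for $W_{st}$ follows. The components of $r_s$ are linear combinations of $\cos\theta$ and $\sin\theta$, which gives the third identity.

Put $\langle f_1, f_2 \rangle = \int (f_1 f_2 - \partial_{\theta} f_1 \partial_{\theta} f_2)\, d\theta$, so that $pI_j(\phi) = \langle f,f \rangle$. Let $u>0$ be a support function of the convex curve $r(\Gamma_j)$, so that $u + u_{\theta\theta} = 1/k$. Then
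$$\langle f, u \rangle = \int \phi_s\, ds = 0, \qquad \langle u, u \rangle = \int u\, ds>0.$$
Choose $\lambda$ with $\int (f - \lambda u)\, d\theta=0$. Wirtinger's inequality gives $\langle f,f \rangle + \lambda^2 \langle u,u \rangle \le 0$. So $\langle f,f \rangle \le 0$, and equality forces $\lambda=0$ and $f_{\theta\theta}+f=0$.

(iv) By Lemma \ref{lemreduce}(i) we have $d(n \times W)=0$. The tangential part of this equation is the Codazzi equation for $W$. Since also $A^* \cdot W=0$,
$$\Div (W^* \nabla \phi) = W^* \cdot \nabla^2 \phi = -2p \det W.$$
Integrating and using (iii),
$$-2 \int_{\Sigma} p \det W = \int_{\partial\Sigma} (W_{st} \phi_s - W_{ss} \phi_t)\, ds = \sum_j I_j(\phi) \le 0.$$
In the interior, $A>0$ and $A^* \cdot W=0$ imply $\det W \le 0$, with equality only where $W=0$. Hence $W=0$. Then $v(\phi,0)$ is constant, and $\phi = v \cdot r$.
\end{proof}

\section{The embedding problem for nearby metrics} \label{secopen}

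In this section we prove Theorems \ref{thmopen} and \ref{thmcrit}. We use the geodesic coordinates of $g_0$. Take $\delta$ so small that Theorem \ref{thmlinear} applies, that $r_0$ is an embedding of $\Sigma_{\delta}$ with $p>0$, and that $K_t>0$ for $|t| \le \delta$. By Theorem \ref{thmtechnical}(ii) we can choose $h_1, \ldots, h_{3J}$ with $D\cH(h_a) = a$ at $g_0$.

To remove rigid motions, fix an interior point $x_0$ of $\Sigma$ away from the collars. Let $\cX$ be the space of smooth maps $\tau$ such that $\tau(x_0)=0$ and $d\tau(x_0) = dr_0(x_0) \circ S$ for some $g_0$-symmetric endomorphism $S$. We use the same letter on $\Sigma$ and on $\Sigma_{\delta}$. If $r$ is $C^1$ close to $r_0$, then a unique small rigid motion takes $r$ into $r_0 + \cX$. Moreover $\cX$ is a complement to the infinitesimal rigid motions $c + c' \times r$.

\begin{proposition} \label{propinverse}
Let $r$ be smooth and $C^{10}$ close to $r_0$ on $\Sigma_{\delta}$. For every smooth $h$, the equation $L_r \tau - h_a = h$ has a unique solution $(\tau,a) \in \cX \times \R^{3J}$. For a fixed integer $d \ge 10$ and all $m$,
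\begin{equation} \label{tame}
\| \tau \|_{C^m} + |a| \le C_m \left( \| h \|_{C^{m+d}} + \| r \|_{C^{m+d}} \| h \|_{C^d} \right).
\end{equation}
\end{proposition}

\begin{proof}
Divide $P$ and $Q$ by a positive function, depending smoothly on the $2$-jet of $r$, so that $P$ has the form (\ref{form}). Then $P \in \mathcal{N}$ and $[P]_{m+2} \le C\| r \|_{C^{m+5}}$. Define
$$T_r(\phi,a) = \bigg( P\phi - Qh_a, \ \Big( \int_{\Gamma_j} \eta(\phi,h_a) \Big)_{j<J}, \ \phi(x_0), \ d\phi(x_0) \bigg).$$
The entries after the first form a vector in $\R^{3(J-1)+3} = \R^{3J}$. The circles $\Gamma_1, \ldots, \Gamma_{J-1}$ generate the first homology of $\Sigma_{\delta}$.

We claim that $T_{r_0}$ is injective on $H^6 \times \R^{3J}$. If $T_{r_0}(\phi,a)=0$ then $\eta(\phi,h_a)$ is exact. By Lemma \ref{lemreduce}, $h_a = L_{r_0}\tau$ for some $\tau \in C^3$, so $a=0$ by Theorem \ref{thmtechnical}(ii). By Theorem \ref{thmtechnical}(iv), $\phi = c \cdot r_0$ on $\Sigma$, and the conditions at $x_0$ give $c=0$. Theorem \ref{thmlinear}(iii) now proves the claim.

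It follows that for $r$ close to $r_0$ in $C^{10}$ and all $\phi \in H^7$,
\begin{equation} \label{low}
\| \phi \|_6 + |a| \le C \| T_r(\phi,a) \|_{H^5 \times \R^{3J}}.
\end{equation}
Indeed, otherwise there are $r_i \rightarrow r_0$ and $(\phi_i,a_i)$ with $\| \phi_i \|_6 + |a_i|=1$ and $T_{r_i}(\phi_i,a_i) \rightarrow 0$. A subsequence converges weakly in $H^6 \times \R^{3J}$ and strongly in $H^5 \times \R^{3J}$. The limit lies in the kernel of $T_{r_0}$, so it is zero. This contradicts Theorem \ref{thmlinear}(i) with $m=5$.

For $m \ge 6$ take $G$ from Theorem \ref{thmlinear}(ii). The operator $(\psi,a) \mapsto T_r(G\psi,a)$ on $H^m \times \R^{3J}$ is a compact perturbation of the identity. It is injective by (\ref{low}), and hence surjective. So for smooth $h$ the system
$$T_r(\phi,a) = \bigg( Qh, \ \Big( - \int_{\Gamma_j} \eta(0,h) \Big)_{j<J}, \ 0, \ 0 \bigg)$$
has a solution with $\phi \in H^{m+1}$. By (\ref{low}) this solution does not depend on $m$, so it is smooth.

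The form $\eta(\phi, h+h_a)$ is now exact, and Lemma \ref{lemreduce} gives $\tau$ with $L_r \tau = h + h_a$. Adding an infinitesimal rigid motion puts $\tau$ in $\cX$. Tame estimates for $(\phi,a)$ follow from (\ref{low}), Theorem \ref{thmlinear}(i) and Sobolev embedding. The map $\tau$ is obtained from $(\phi,a,h)$ by differential operators and one integration, so (\ref{tame}) follows.

Finally suppose $L_r \tau = h_a$. Subtract a constant vector from $\tau$ so that $\phi = r \cdot \tau$ and $d\phi$ vanish at $x_0$. Then $T_r(\phi,a)=0$, so $a=0$ and $\phi=0$. By Lemma \ref{lemreduce}, $\tau$ is an infinitesimal rigid motion. This proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmopen}]
The map $\Phi(r,a) = dr \cdot dr - h_a$ on $(r_0 + \cX) \times \R^{3J}$ is smooth and tame. By Proposition \ref{propinverse}, its derivative has an inverse $V_r$ satisfying tame estimates. The family $V_r$ is continuous, because $V_{r'} - V_r = V_{r'} (L_r - L_{r'}) V_r$, where $L_r - L_{r'}$ acts on the first component. The Nash-Moser theorem gives a smooth tame local inverse of $\Phi$. Maps close to $r_0$ are embeddings.
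\end{proof}

\begin{remark}
By Theorem \ref{thmtechnical}(ii), the derivative of $g \mapsto a$ at $g_0$ is $-D\cH$. So the metrics of embeddings near $r_0$ form a submanifold $\{a=0\}$ of codimension $3J$, which is tangent at $g_0$ to $\{ \cH=0\}$. The two sets differ only at higher order.
\end{remark}

We next return from $\Sigma_{\delta}$ to $\Sigma$. Fix a linear extension operator $E$ from $\Sigma$ to $\Sigma_{\delta}$ which is bounded on every $C^m$.

\begin{lemma} \label{lemsigma}
Let $r$ be an Alexandrov-Nirenberg surface which is $C^d$ close to $r_0$. For smooth $h$ on $\Sigma$, the equation $L_r\tau - h_a = h$ has a unique solution $(\tau,a) \in \cX \times \R^{3J}$ on $\Sigma$. It depends continuously on $h$ in $C^{\infty}$, and $\| \tau \|_{C^0} + |a| \le C \| h \|_{C^d}$ with $C$ independent of $r$.
\end{lemma}

\begin{proof}
For existence and the estimates, apply Proposition \ref{propinverse} to $r_0 + E(r-r_0)$ and $Eh$, and restrict to $\Sigma$.

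If $L_r\tau = h_a$ on $\Sigma$, then $D\cH(h_a)=0$ at the metric of $r$. This metric is close to $g_0$, so $a=0$. By Theorem \ref{thmtechnical}(iv) and Lemma \ref{lemreduce}, $\tau$ is an infinitesimal rigid motion, and so $\tau=0$.
\end{proof}

Since no boundary values can be prescribed, they are determined by $h$. The next lemma shows that changes in the interior can produce almost any boundary values.

\begin{lemma} \label{leminterior}
For every $\zeta \in C^{\infty}(\partial\Sigma)$ there is a sequence $\tau_i \in \cX$ such that $L_{r_0} \tau_i$ is supported in the interior of $\Sigma$ and $r_0 \cdot \tau_i \rightarrow \zeta$ in $C^{\infty}(\partial \Sigma)$.
\end{lemma}

\begin{proof}
Call a tensor \emph{flat} if it vanishes to infinite order on $\partial \Sigma$. With $P$ in the form (\ref{form}),
$$P(t^{l+1} \psi(s)) = (l+1)^2 k \psi\, t^l + O(t^{l+1}), \quad l \ge 0.$$
So we can solve for Taylor coefficients and apply Borel's lemma, to get a smooth $\phi$ with $\phi = \zeta$ on $\partial\Sigma$ and $P\phi$ flat.

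For $\eta = \eta(\phi,0)$, the form $d\eta$ is then flat. On $\Gamma_j$ we have $\eta(\partial_s) = \pm W_{st}\, \partial_s r_0$, so $\int_{\Gamma_j} \eta=0$ by Theorem \ref{thmtechnical}(iii). Integrating $\eta$ along $\Gamma_j$, and then in $t$, gives $y$ on the collar with $dy - \eta$ flat. Let $\chi(t)$ be a cutoff supported in the collars and equal to $1$ near $t=0$. Put $\tau = \chi (v(\phi,0) + y \times r_0) \in \cX$. Then $r_0 \cdot \tau = \zeta$ on $\partial \Sigma$, and $h = L_{r_0}\tau$ is flat by (\ref{dtau}).

Being flat, $h$ is a $C^{\infty}$ limit of tensors $h^{(i)}$ supported in the interior. Solve $L_{r_0} \tau_i - h_{a} = h^{(i)}$ by Lemma \ref{lemsigma}. Applying $D\cH$ gives $a=0$, and $\tau_i \rightarrow \tau$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcrit}]
For a metric $g$ on $\Sigma$ near $g_0$, let $(r(g), a(g)) = \Phi^{-1}(g_0 + E(g-g_0))$. Define
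$$\cO(g) = \partial_s n |_{\partial\Sigma}, \quad \textrm{where $n$ is the normal of } r(g).$$
Let $\mathcal{U}$ be a small $C^{2d+2}$ ball about $r_0$. Choose $\mathcal{V}$ so small that $r(g)|_{\Sigma} \in \mathcal{U}$ and $a(g)$ is small for $g \in \mathcal{V}$. Clearly (ii) implies (i).

(i) $\Rightarrow$ (ii). We have
$$r_0(s,-\delta) = r_0 - \delta\, \partial_t r_0 - \tfrac12 N \delta^2 n + O(\delta^3),$$
with the right side evaluated at $(s,0)$. For small $\delta$ this point lies in the open cone with vertex $0$ over the disc spanning $r_0(\Gamma_j)$. So $r_0(\partial\Sigma_{\delta})$ lies in the interior of the convex hull of $r_0(\Sigma)$.

The same holds for the extension $r_0 + E(r-r_0)$ of any $r \in \mathcal{U}$. If the metric of $r$ is admissible, this extension has $K<0$ for $t<0$, because $K_t>0$ there. Now apply Lemma \ref{lemtight}(ii).

(iii) $\Rightarrow$ (ii). If $\cO(g)=0$, each boundary curve of $r(g)|_{\Sigma}$ lies in a plane tangent to the surface. Hence $\cH(g + h_{a(g)}) = 0 = \cH(g)$. The map $a \mapsto \cH(g+h_a)$ is injective near $0$, so $a(g)=0$. Thus $r(g)|_{\Sigma}$ is an Alexandrov-Nirenberg surface inducing $g$.

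(ii) $\Rightarrow$ (iii). Let $r \in \mathcal{U}$ be an Alexandrov-Nirenberg surface inducing $g$, and move it into $r_0 + \cX$. On $\Sigma$, the difference $\tau = r(g) - r$ satisfies $L_r \tau - h_{a(g)} = -d\tau \cdot d\tau$. By Lemma \ref{lemsigma} and interpolation,
$$\| \tau \|_{C^0} \le C \| \tau \|^2_{C^{d+1}} \le C \| \tau \|_{C^{2d+2}} \| \tau \|_{C^0}.$$
If $\mathcal{U}$ is small this forces $\tau=0$, and so $\cO(g)=0$.

Finally, let $\tau \in \cX$ be such that $h = L_{r_0}\tau$ is supported in the interior. By Lemma \ref{lemsigma}, $\tau$ is the derivative of $r(g)|_{\Sigma}$ in the direction $h$. Since $\partial_s n = A\partial_s$, Theorem \ref{thmtechnical}(iii) gives
$$D\cO(h) = W \partial_s = \frac{k}{p} (f_{\theta\theta} + f)\, \partial_t r_0, \qquad f = \partial_s (r_0 \cdot \tau).$$
As a function of the boundary values of $r_0 \cdot \tau$, the right side has finite dimensional kernel. These boundary values are dense by Lemma \ref{leminterior}, so $D\cO$ has infinite rank.
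\end{proof}

\section{Metrics with no Alexandrov-Nirenberg embedding} \label{secno}

In this section we prove Theorem \ref{thmno}. By Lemma \ref{leminterior} and Theorem \ref{thmtechnical}(iii), there is a smooth $\tau$ such that $h = L_{r_0}\tau$ is supported in the interior and $\phi = r_0 \cdot \tau$ satisfies
\begin{equation} \label{negative}
\sum_j I_j(\phi) <0.
\end{equation}
Let $W$ be the tensor associated with $\phi$.

Suppose that, along a sequence $\ve \rightarrow 0$, there are $C^2$ Alexandrov-Nirenberg surfaces $\tilde r$ whose metrics satisfy $\| \tilde g - g_0 - \ve h \|_{C^3} < \ve^2$. Tildes denote the quantities attached to $\tilde r$. Approximating $\tilde r$ in $C^2$ by smooth maps shows that it satisfies the Gauss equation, and the Codazzi equation in the sense of distributions. This suffices for the integrations by parts below.

We first show that $\tilde r$ converges to $r_0$ in a weak sense. We use the stability of closed convex surfaces, which follows from Pogorelov's uniqueness theorem \cite{Po} and is made quantitative in \cite{Vo}. It says the following: if $F_i$ and $F$ are closed convex surfaces, and $\varphi_i: F \rightarrow F_i$ are homeomorphisms under which the intrinsic distances converge uniformly, then after isometries of $\R^3$ the maps $\varphi_i$ converge uniformly to the inclusion of $F$.

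This applies to the closed surfaces of Lemma \ref{lemtight}(i). Indeed $\tilde g \rightarrow g_0$, and the plane curves bounding the discs converge in $C^2$ up to congruence. So we may assume that $\tilde r \rightarrow r_0$ uniformly. Then $d\tilde r \rightarrow dr_0$ along $\partial \Sigma$, where $d\tilde r$ is determined by $\tilde g$ and these plane curves.

Since $\tilde p \tilde A \ge 0$, (\ref{darboux}) gives a uniform upper bound for the second derivatives of $\tilde\rho$ along coordinate lines. This bound and the uniform convergence persist if we prolong $\tilde r$ and $r_0$ linearly in $t$ across $\partial\Sigma$. If uniformly semiconcave functions converge uniformly to a $C^1$ function, their derivatives converge locally uniformly. Hence
\begin{equation} \label{C1}
\tilde\rho \rightarrow \rho_0 \ \textrm{ in } C^1(\Sigma), \qquad \tilde p \rightarrow p_0 \ \textrm{ in } C^0(\Sigma).
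\end{equation}
Now integrate $\tilde p \tilde A = \tilde g - \tilde\nabla^2 \tilde\rho$ by parts against smooth tensors. Using (\ref{C1}) and $\tilde A \ge 0$, we obtain
\begin{equation} \label{weak}
\int_{\Sigma} |\tilde A| \le C, \qquad \int_{\Sigma} \Theta \cdot (\tilde A - A_0) \rightarrow 0,
\end{equation}
uniformly for tensors $\Theta$ in any compact subset of $C^0(\Sigma)$.

We compare $\tilde r$ with the smooth surface
$$\hat r = r_0 + \ve \tau - C_0 \ve^2 t \chi(t)\, n_0,$$
where $\chi$ is the cutoff used above. Its metric satisfies $\| \hat g - \tilde g \|_{C^3} \le C\ve^2$. By (\ref{hess}), the last term increases the curvature on $\partial\Sigma$ by $C_0 kN\ve^2 + O(\ve^3)$. Without that term the curvature there is $O(\ve^2)$. Fix $C_0$ large. Then for small $\ve$ we have $\hat K \ge 0$ on $\partial\Sigma$ and $\hat K_t>0$ nearby, so $\hat A \ge 0$ on $\Sigma$.

In what follows all contractions, derivatives and integrals are taken with respect to $\hat g$. Put
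$$V = \tilde A - \hat A, \qquad \psi = \tilde\rho - \hat\rho, \qquad K' = \det \tilde A.$$
Then $|K' - \hat K| \le C\ve^2$ and $K' \ge \mathrm{dist}(\cdot, \partial\Sigma)/C$. Since $\tilde A$ and $\hat A$ are nonnegative, $\tilde A^* \cdot \hat A \ge 2 (K' \hat K)^{1/2}$, and therefore
\begin{equation} \label{detV}
\det V \le \left( \sqrt{K'} - \sqrt{\hat K} \right)^2 \le C \min \left( \ve^2, \frac{\ve^4}{\mathrm{dist}(\cdot,\partial\Sigma)} \right).
\end{equation}
The right side has integral $o(\ve^2)$.

By (\ref{darboux}),
$$\nabla^2 \psi = - \tilde p \tilde A + \hat p \hat A + \ve^2 \Theta, \qquad \ve^2 \Theta := \tilde g - \hat g + (\nabla^2 - \tilde\nabla^2) \tilde\rho.$$
By (\ref{C1}), the tensors $\Theta$ lie in a compact subset of $C^0(\Sigma)$. We also have the algebraic identities
$$V^* \cdot \tilde A = \det V + K' - \hat K, \qquad V^* \cdot \hat A = -\det V + K' - \hat K.$$
It follows that
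$$V^* \cdot \nabla^2 \psi = -(\tilde p + \hat p) \det V - (\tilde p - \hat p)(K' - \hat K) + \ve^2\, V^* \cdot \Theta.$$
Then (\ref{C1}), (\ref{weak}) and (\ref{detV}) give
\begin{equation} \label{lower}
\int_{\Sigma} V^* \cdot \nabla^2 \psi \ge -o(\ve^2).
\end{equation}

We now compute the same integral by parts. The Codazzi equations for the two surfaces give $|\Div V^*| \le C\ve^2 |\tilde A|$. Since $d\psi \rightarrow 0$ uniformly, the interior term is $o(\ve^2)$.

On $\partial\Sigma$ we have $\hat g = g_0 + O(\ve^2)$. Also $\tilde A(\partial_s, \cdot)=0$ there, because $\tilde n$ is constant on each $\Gamma_j$. As $W$ is the variation of $A$ near $\partial\Sigma$, and $W_{ss}=0$ on $\partial \Sigma$,
$$V_{ss} = O(\ve^2), \qquad V_{st} = -\ve W_{st} + O(\ve^2).$$
The boundary term involves only these two components of $V$. Using $d\psi \rightarrow 0$ again,
\begin{equation} \label{bdry}
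\int_{\Sigma} V^* \cdot \nabla^2 \psi = \int_{\partial\Sigma} (V_{st} \psi_s - V_{ss} \psi_t)\, ds + o(\ve^2) = -\ve \int_{\partial\Sigma} W_{st} \psi_s\, ds + o(\ve^2).
\end{equation}

It remains to find $\psi_s$. The curve $\tilde r|_{\Gamma_j}$ is planar, and its line element and curvature differ from those of $r_0|_{\Gamma_j}$ by $O(\ve^2)$. So it lies within $O(\ve^2)$, in $C^1$, of a congruent copy of $r_0|_{\Gamma_j}$. Hence
$$\partial_s \tilde\rho = \partial_s \rho_0 + c \cdot \partial_s r_0 + O(\ve^2),$$
for a constant vector $c$ depending on $j$ and $\ve$. On the other hand, $\partial_s \hat\rho = \partial_s \rho_0 + \ve \phi_s + O(\ve^2)$. By Theorem \ref{thmtechnical}(iii) the vector $c$ contributes nothing to (\ref{bdry}), and we conclude that
$$\int_{\Sigma} V^* \cdot \nabla^2 \psi = \ve^2 \sum_j I_j(\phi) + o(\ve^2).$$
In view of (\ref{negative}), this contradicts (\ref{lower}). The first assertion of Theorem \ref{thmno} is proved.

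The metrics $g_0 + \ve h$ are admissible for small $\ve$ and tend to $g_0$. So every neighborhood of $g_0$ contains a nonempty open set of admissible metrics, none of which is induced by an Alexandrov-Nirenberg surface. Since $r_0$ was arbitrary, the second assertion follows. \qed

\medskip

Finally, by Lemma \ref{lemtight}(ii), a $C^3$ isometric immersion of a closed surface as in Corollary \ref{corclosed} would restrict to an Alexandrov-Nirenberg surface inducing $g$. Theorem \ref{thmno} excludes this, which proves the corollary.

\end{document}
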